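\documentclass[a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}

\newcommand{\XX}{\mathcal X}
\newcommand{\DD}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{mydef}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\title{A nodal Fano threefold without toric degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
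We show that a certain intersection of a quadric and a cubic with $34$ ordinary double points does not degenerate to any normal toric variety. The obstruction is a pencil with three non-reduced members. It also rules out $\QQ$-Gorenstein toric Fano degenerations for some smooth Fano hypersurfaces in toric manifolds that have a torus action of complexity one.
\end{abstract}

\section*{Introduction}

Batyrev \cite{Ba} proposed to construct the mirror of a Fano variety from a degeneration to a toric variety. Galkin \cite{Ga} found all smooth Fano threefolds with a nodal toric limit. They make up about half of the list, and he suggested that limits with worse singularities might cover more.

Once arbitrary normal toric limits are allowed, degenerations exist for all families of del Pezzo surfaces \cite{HP}, for Fano threefolds of Picard number one \cite{ILP}, and for spherical varieties \cite{AB}. Their existence for every Fano manifold is a part of Przyjalkowski's conjecture on toric Landau--Ginzburg models \cite{Pr}. It is also the standing assumption in the classification of Fano varieties by their mirrors \cite{ACC,Co}. So one is led to ask:
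\begin{quote}
\emph{Does every Fano variety with mild singularities degenerate to a normal toric variety?}
\end{quote}
Some orbifold del Pezzo surfaces have no toric Fano limit, because their anticanonical system is empty \cite{CH}. This argument says nothing when $-K$ is very ample.

Theorem~\ref{thm:threefold} gives a negative answer in the setting of \cite{Ga}, that is, for anticanonically embedded threefolds with ordinary double points. Theorem~\ref{thm:manifolds} gives smooth examples in which a torus has orbits of codimension one. Both follow from a general obstruction, Theorem~\ref{thm:obstruction}. In Section~\ref{sec:applications} we show that for a class of varieties of complexity one it is the only obstruction.

For varieties of complexity one, Ilten and S\"u\ss\ \cite{IS} described the normal limits of \emph{equivariant} test configurations, and the non-reduced members of the invariant pencil govern their answer. Here the degenerations are not assumed to be equivariant or isotrivial. Our proof runs the minimal model program on the total space, as de Fernex and Hacon do in \cite{dFH} (see also \cite{MZ}). The idea of getting an obstruction from a function that fails to count lattice points was used in representation theory by Kahle and Micha\l ek \cite{KMi}.

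\tableofcontents

\section{The statements}\label{sec:claim}

We work over $\CC$. Toric varieties are normal. For singularities of pairs we follow \cite{KM}. A normal projective variety is \emph{almost Fano} if $-K$ is $\QQ$-Cartier, nef and big.

\begin{mydef}\label{def:degeneration}
A \emph{degeneration} is a flat projective morphism $\pi\colon\XX\to C$ with normal connected fibers $X_t$, where $C$ is a smooth connected algebraic curve with a marked point $0$. It is \emph{toric} if $X_0$ is a toric variety. It is \emph{anticanonical} if $-K_\XX$ is $\QQ$-Cartier, and nef and big over $C$.
\end{mydef}

Every $\QQ$-Gorenstein family of Fano varieties is anticanonical. We put no restriction on the singularities of the toric fiber.

\begin{mydef}\label{def:fibering}
Let $F$ be a Weil divisor on a normal projective variety $Y$. We call $|F|$ a \emph{fibering pencil} if it has no fixed components and
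\[
h^0(Y,mF)=m+1\qquad\text{for all } m\ge0.
\]
A member of the pencil is \emph{non-reduced} if one of its components has multiplicity at least $2$.
\end{mydef}

The fibers of a surjective morphism $Y\to\PP^1$ with connected fibers form a fibering pencil. Fibering pencils are preserved by birational maps that are isomorphisms in codimension one.

\begin{thm}\label{thm:obstruction}
Let $\XX\to C$ be an anticanonical toric degeneration of relative dimension $n$. For all $t$ outside a countable subset of $C$ the following holds.
\begin{enumerate}
\item For every effective Weil divisor $D$ on $X_t$ there is a rational convex polytope $P\subset\RR^n$ such that
\[
h^0(X_t,mD)=\#(mP\cap\ZZ^n)\qquad\text{for all } m\ge1.
\]
\item Every fibering pencil on $X_t$ has at most two non-reduced members.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:threefold}
Let $V\subset\PP^5$ be given by the equations
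\[
x_1x_2x_3=y_1y_2y_3,\qquad x_1^2+x_2^2+x_3^2=y_1^2+y_2^2+y_3^2 .
\]
\begin{enumerate}
\item $V$ is a Fano threefold with $\Pic(V)=\ZZ K_V$. Its singularities are $34$ ordinary double points.
\item There is no toric degeneration, anticanonical or not, with $X_t\cong V$ for $t\neq0$.
\item $V$ has a projective small resolution $\widetilde V$ with $H^1(\widetilde V,T_{\widetilde V})=0$. This smooth almost Fano threefold is not a fiber of any anticanonical toric degeneration.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:manifolds}
For every $n\ge9$ there is a smooth Fano $n$-fold $Y$ with the following properties.
\begin{enumerate}
\item $Y$ is the hypersurface $x_1y_1^2+x_2y_2^2+x_3y_3^2=0$ in a smooth projective toric variety. For $n\ge15$ this toric variety can be chosen to be Fano.
\item A torus of dimension $n-1$ acts faithfully on $Y$.
\item No Fano manifold deformation equivalent to $Y$ is a fiber of an anticanonical toric degeneration.
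\end{enumerate}
\end{thm}

Here deformation equivalence is generated by smooth families of Fano manifolds.

\begin{rem}
The dimension in Theorem~\ref{thm:threefold}(3) is the smallest possible. A smooth almost Fano surface deforms to a del Pezzo surface. Del Pezzo surfaces of degree at least $6$ are toric, and the other families have anticanonical toric degenerations by \cite{HP}.
\end{rem}

\section{A proof of the obstruction}\label{sec:proof}

\subsection*{An outline}
Let $D$ be an effective divisor on a very general fiber.
\begin{description}
\item[(i)] After a base change, $D$ extends to a divisor $\DD$ on $\XX$.
\item[(ii)] There is a birational model $\XX'$ of $\XX$ on which $\DD$ becomes nef.
\item[(iii)] The special fiber of $\XX'$ is again normal and toric.
\item[(iv)] On this model the number of sections of $m\DD$ does not jump at $0$, so it counts lattice points.
\item[(v)] For a pencil the polytope is a segment, and each non-reduced member accounts for one of its ends.
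\end{description}
Step (iii) is the main one. The torus acts only on $X_0$, so we cannot choose the map $\XX\dashrightarrow\XX'$ to be equivariant.

\medskip

We use the following results.

\begin{thm}[{\cite[Corollary 1.4.3 and Theorem 1.2]{BCHM}}]\label{thm:BCHM}
Let $(Z,\Gamma)$ be a klt pair, projective over a quasi-projective variety $C$. Then $Z$ has a small projective $\QQ$-factorialization. If $\Gamma$ is big over $C$ and $K_Z+\Gamma$ is pseudo-effective over $C$, then $(Z,\Gamma)$ has a log terminal model over $C$.
\end{thm}

\begin{prop}[{\cite[Theorem 5.50, Proposition 5.51, Corollary 5.25]{KM}}]\label{prop:KM}
Let $Z$ be a normal variety and $S\subset Z$ a prime Cartier divisor.
\begin{enumerate}
\item If $K_Z$ is $\QQ$-Cartier and $S$ is normal and klt, then $(Z,S)$ is plt near $S$.
\item If $(Z,S+\Gamma)$ is plt for some $\Gamma\ge0$, then $S$ is normal.
\item If $Z$ is klt, then $\OO_Z(D)$ is Cohen--Macaulay for every $\QQ$-Cartier Weil divisor $D$.
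\end{enumerate}
\end{prop}

\begin{prop}[see \cite{CLS}]\label{prop:toric}
Let $X$ be a projective toric $n$-fold with reduced toric boundary $B$.
\begin{enumerate}
\item One has $K_X+B\sim0$, and $(X,B)$ is log canonical. Every divisor over $X$ of discrepancy $-1$ with respect to $(X,B)$ is toric. If $K_X$ is $\QQ$-Cartier, then $X$ is klt.
\item For every effective Weil divisor $D$ there is a rational polytope $P\subset\RR^n$ such that $\bigoplus_m H^0(X,mD)$ is the semigroup ring of the lattice points in the cone over $P\times\{1\}$.
\item If a Weil divisor $D$ is $\QQ$-Cartier and nef, then $H^i(X,\OO_X(D))=0$ for $i>0$.
\end{enumerate}
\end{prop}

The assertion on discrepancy $-1$ is checked on a toric resolution: log canonical places of a simple normal crossing pair are monomial valuations.

\medskip

Let $\XX\to C$ be as in Theorem~\ref{thm:obstruction}, and let $\eta$ be the generic point of $C$. For $t$ outside a countable set, $X_t$ is isomorphic as a scheme to the geometric generic fiber, compatibly with an isomorphism of the ground fields \cite[Lemma 2.1]{Vi}. So it suffices to prove part (1) for an effective Weil divisor $D$ on the geometric generic fiber.

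Such a divisor is defined over a finite extension of $\CC(C)$. A finite base change preserves all our assumptions: the total space remains normal because the fibers are normal, and $K_{\XX/C}$ pulls back. Thus we may assume that $D$ is a divisor on $X_\eta$. Let $\DD$ be its closure in $\XX$.

The variety $\XX$ is smooth at the smooth points of $X_0$, so $K_{X_0}=K_\XX|_{X_0}$ is $\QQ$-Cartier. Hence $X_0$ is klt. After shrinking $C$ around $0$, we may assume that $C$ is affine and $(\XX,X_0)$ is plt. By the base point free theorem, $|-rK_\XX|$ is free for some $r\ge2$. Write $\Delta$ for $1/r$ times a general member of this system. Then $(\XX,X_0+\Delta)$ is plt, $\Delta$ is big over $C$, and
\begin{equation}\label{eq:trivial}
r(K_\XX+\Delta)\sim0.
\end{equation}

Pass to a small $\QQ$-factorialization of $\XX$. There $\Delta+\varepsilon\DD$ is a big klt boundary for small rational $\varepsilon>0$, and $K+\Delta+\varepsilon\DD\sim_\QQ\varepsilon\DD$. By Theorem~\ref{thm:BCHM} this pair has a log terminal model $\XX'\to C$. We denote birational transforms on $\XX'$ by primes.

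The variety $\XX'$ is $\QQ$-factorial, the map $\XX\dashrightarrow\XX'$ extracts no divisors, and $\DD'$ is nef over $C$. On a common resolution, the pullback of $\DD$ from the $\QQ$-factorialization is the pullback of $\DD'$ plus an effective divisor exceptional over $\XX'$. Therefore
\begin{equation}\label{eq:sections}
H^0(X_\eta,mD)=H^0(X'_\eta,m\DD'_\eta)\qquad\text{for all } m\ge0.
\end{equation}

Every component of the fiber of $\XX'$ over $0$ is the transform of a divisor of $\XX$ lying over $0$. So $X_0$ is not contracted, and this fiber is the prime Cartier divisor $X_0'$. By \eqref{eq:trivial}, the pairs
\begin{equation}\label{eq:pairs}
(\XX,X_0+\Delta)\qquad\text{and}\qquad(\XX',X_0'+\Delta')
\end{equation}
have the same discrepancies. This remains true if we keep $\XX'$ fixed and replace $\Delta$ by another general choice.

\begin{lem}\label{lem:normal}
The variety $\XX'$ is klt and $X_0'$ is normal.
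\end{lem}
\begin{proof}
The only divisor of discrepancy at most $-1$ for the first pair in \eqref{eq:pairs} is $X_0$. Hence the second pair is plt. Now use the $\QQ$-factoriality of $\XX'$ and Proposition~\ref{prop:KM}(2).
\end{proof}

\begin{lem}\label{lem:extracted}
Every prime divisor $E\subset X_0'$ that is exceptional over $X_0$ defines a toric valuation on $X_0$.
\end{lem}
\begin{proof}
Both special fibers are normal Cartier divisors, so the total spaces are smooth at their points of codimension one. Thus adjunction turns the pairs \eqref{eq:pairs} into $(X_0,\Delta|_{X_0})$ and $(X_0',\Delta'|_{X_0'})$. These two pairs have the same discrepancies, as one sees by restricting to the transform of $X_0$ on a common log resolution. Since $\Delta'|_{X_0'}$ is effective,
\[
a(E,X_0,\Delta|_{X_0})\le0 .
\]
The system $|-rK_\XX|$ is free, so we can choose $\Delta$ not containing the center of $E$ on $X_0$. This gives $a(E,X_0)\le0$.

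An exceptional divisor whose center meets the smooth locus has positive discrepancy. Hence the center of $E$ lies in the singular locus of $X_0$, and so in the toric boundary $B$. The divisor $B\sim-K_{X_0}$ is $\QQ$-Cartier, and therefore
\[
a(E,X_0,B)<a(E,X_0)\le0.
\]
The number on the left is an integer because $K_{X_0}+B\sim0$, and it is at least $-1$. So it equals $-1$, and $E$ is toric by Proposition~\ref{prop:toric}(1).
\end{proof}

\begin{prop}\label{prop:stilltoric}
The variety $X_0'$ is toric.
\end{prop}
\begin{proof}
Only finitely many prime divisors of $X_0'$ are exceptional over $X_0$. By Lemma~\ref{lem:extracted} they all appear on some projective toric resolution $Z\to X_0$. Then every prime divisor of $X_0'$ is a prime divisor of $Z$.

Take an effective ample Cartier divisor $H$ on $X_0'$. Pull it back to a resolution of the map $Z\dashrightarrow X_0'$, and let $H_Z$ be the pushforward of the result to $Z$. As spaces of rational functions,
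\[
H^0(X_0',mH)=H^0(Z,mH_Z).
\]
Indeed, the inclusion $\subset$ holds because pullback and pushforward preserve effectivity. The inclusion $\supset$ holds because the conditions defining the left side are among those defining the right side. So $X_0'=\Proj\bigoplus_mH^0(Z,mH_Z)$, which is toric by Proposition~\ref{prop:toric}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}(1)]
The divisor $\DD'$ does not contain $X_0'$ and is Cartier along the smooth locus of $X_0'$. So it restricts to an effective Weil divisor $D_0$ on $X_0'$, which is $\QQ$-Cartier and nef.

The sheaf $\OO_{\XX'}(m\DD')$ is flat over $C$. It is Cohen--Macaulay by Lemma~\ref{lem:normal} and Proposition~\ref{prop:KM}(3). Its restriction to $X_0'$ is therefore Cohen--Macaulay, and agrees with $\OO_{X_0'}(mD_0)$ outside a subset of codimension two. Hence
\[
\OO_{\XX'}(m\DD')|_{X_0'}=\OO_{X_0'}(mD_0).
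\]
By Propositions~\ref{prop:stilltoric} and~\ref{prop:toric}(3), this sheaf has no higher cohomology. Semicontinuity and the constancy of the Euler characteristic give
\[
h^0(X'_\eta,m\DD'_\eta)=h^0(X_0',mD_0).
\]
It remains to apply \eqref{eq:sections} and Proposition~\ref{prop:toric}(2).
\end{proof}

\section{Computation for a pencil}\label{sec:pencil}

\begin{lem}\label{lem:hilbert}
Let $F_1,\dots,F_k$ be distinct members of a fibering pencil on $Y$. Let $\mu_i$ be the largest multiplicity of a component of $F_i$, and put $D=\sum_i(F_i)_{\rm red}$. Then
\[
h^0(Y,mD)=1+\sum_{i=1}^k\Big\lfloor\frac m{\mu_i}\Big\rfloor .
\]
\end{lem}
\begin{proof}
Let $f\colon Y\dashrightarrow\PP^1$ be the map given by the pencil, so that $F_i=f^*p_i$. The inclusion
\[
f^*H^0\big(\PP^1,m\textstyle\sum p_i\big)\subset H^0\big(Y,m\textstyle\sum F_i\big)
\]
is an equality, as both sides have dimension $mk+1$. Since $D\le\sum F_i$, every element of $H^0(Y,mD)$ has the form $f^*g$, where $g$ is regular outside the points $p_i$. If $g$ has a pole of order $e_i$ at $p_i$, then $f^*g$ belongs to $H^0(Y,mD)$ exactly when $e_i\mu_i\le m$ for all $i$.
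\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}(2)]
Apply Lemma~\ref{lem:hilbert} to $k\ge1$ non-reduced members, so that all $\mu_i\ge2$. Let $P$ be the polytope that part (1) attaches to $D$. The function $h^0(mD)$ grows linearly, so $P$ is a segment. Since $h^0(D)=1$, this segment contains exactly one lattice point. Thus, in an integral coordinate on its line, $P=[-a,b]$ with rational $a,b\in[0,1)$. We obtain
\[
\lfloor ma\rfloor+\lfloor mb\rfloor=\sum_{i=1}^k\Big\lfloor\frac m{\mu_i}\Big\rfloor\qquad\text{for all } m\ge1.
\]
Put $N=\mu_1\cdots\mu_k$. When $m$ passes from $N-1$ to $N$, the right side increases by $k$ and the left side by at most $2$. So $k\le2$.
\end{proof}

\section{The description of the examples}\label{sec:examples}

\subsection*{The threefold}

\begin{proof}[Proof of Theorem~\ref{thm:threefold}(1)]
The quadric is smooth, so a point of $V$ is singular exactly when for some $\lambda\in\CC$
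\[
x_jx_k=\lambda x_i,\qquad y_jy_k=\lambda y_i\qquad\text{whenever }\{i,j,k\}=\{1,2,3\}.
\]

If $\lambda=0$, then just one $x_i$ and one $y_j$ are nonzero, and $x_i=\pm y_j$. This gives $18$ points. Suppose that $i=j=1$ and put $x_1=1$. The quadric expresses $y_1$ as an invertible function of $x_2,x_3,y_2,y_3$. The remaining equation $x_2x_3=y_1y_2y_3$ defines an ordinary double point.

If $\lambda\neq0$, rescale the coordinates so that $\lambda=1$. Each of the triples $x,y$ is then either zero or a triple of signs with product $1$. The quadric excludes the case where exactly one of them is zero. This gives $16$ points, which are permuted transitively by changes of signs. Near $(1:\dots:1)$ put $x_i=e^{\alpha_i}$ and $y_i=e^{\beta_i}$. The cubic becomes the four-dimensional space $\{\sum\alpha_i=\sum\beta_i\}/\CC(1,\dots,1)$. On it the equation of the quadric begins with $2(\sum\alpha_i^2-\sum\beta_i^2)$. This form is nondegenerate there, since the space is $v^\perp/\CC v$ for the isotropic vector $v=(1,\dots,1)$.

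So $V$ is a normal irreducible complete intersection with $34$ ordinary double points, and $-K_V=\OO_V(1)$. By the Grothendieck--Lefschetz theorem this class generates $\Pic(V)$.
\end{proof}

Now we construct the resolution and the pencil. Consider the conic
\[
Q=\{u_1^2+u_2^2+u_3^2=0\}\subset\PP^2 .
\]
The group $G=(\ZZ/2)^2$ acts on it by changing signs of the coordinates. The involution $u_a\mapsto-u_a$ fixes the two points of $Q$ with $u_a=0$, and $u_a$ gives a local coordinate at each of them. The quotient map $Q\to Q/G\cong\PP^1$ is $(u_1^2:u_2^2:u_3^2)$. Denote its three branch points $\{u_a^2=0\}$ by $p_a$.

Let $G$ act diagonally on $Q^3$. We write a point of $Q^3$ as a matrix $u=(u_{ja})$ whose rows, taken up to scaling, are points of $Q$. Each row has at most one zero. The points with a nontrivial stabilizer are the matrices with a zero column. They form a set $S$ of $24$ points. The stabilizer of such a point has order two and acts on the tangent space by $-1$.

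Let $W\to Q^3$ be the blow-up of $S$, and put
\[
\widetilde V=W/G.
\]
The stabilizers on $W$ are generated by reflections in the exceptional planes. So $\widetilde V$ is a smooth projective threefold, and $W\to\widetilde V$ is branched along $12$ disjoint planes with normal bundle $\OO(-2)$.

\begin{lem}\label{lem:three}
The threefold $\widetilde V$ has a fibering pencil with three non-reduced members.
\end{lem}
\begin{proof}
The first projection $Q^3\to Q$ induces a morphism $\widetilde V\to Q/G$ with general fiber $Q^2$. The pullback of $p_a$ to $W$ contains the transform of the divisor $\{u_{1a}=0\}$ with multiplicity $2$. The map $W\to\widetilde V$ is \'etale at the generic points of this transform. So the fiber over $p_a$ has a component of multiplicity $2$, for $a=1,2,3$.
\end{proof}

\begin{lem}\label{lem:small}
There is a birational morphism $\varphi\colon\widetilde V\to V$ that contracts no divisors.
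\end{lem}
\begin{proof}
For $\sigma\in S_3$ put $s_\sigma=u_{1\sigma(1)}u_{2\sigma(2)}u_{3\sigma(3)}$. Let $x_1,x_2,x_3$ be the monomials $s_\sigma$ with $\sigma$ even, and $y_1,y_2,y_3$ those with $\sigma$ odd. Both $x_1x_2x_3$ and $y_1y_2y_3$ equal the product of all nine entries of $u$. Also
\[
\textstyle\sum x_i^2-\sum y_i^2=\det(u_{ja}^2)=0,
\]
because the matrix $(u_{ja}^2)$ kills the vector $(1,1,1)$. Changing the sign of a column multiplies all $s_\sigma$ by $-1$. So we get a $G$-invariant rational map $Q^3\dashrightarrow V$.

As each row has at most one zero, all $s_\sigma$ vanish only at the points of $S$. At such a point each $s_\sigma$ is a unit times one of the three entries of the zero column, and these entries are local coordinates. So the $s_\sigma$ generate the ideal of $S$. We obtain a morphism $\varphi\colon\widetilde V\to V$ that embeds each of the $12$ planes linearly.

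Let $U\subset Q^3$ be the set of matrices with at most one zero entry for which $(u_{ja}^2)$ has rank $2$. Its complement has dimension one. It suffices to show that $\varphi$ is injective on $U/G$.

Let $u,u'\in U$ have the same image. The vanishing of the $s_\sigma$ determines the position of the zero entry, if there is one. So we may assume that all entries of $u$ and $u'$ outside the position $(1,1)$ are nonzero. Put $w_{ja}=u'_{ja}/u_{ja}$ where this is defined. The product $\prod_jw_{j\sigma(j)}$ is the same for all $\sigma$ with $s_\sigma\ne0$. Rescaling the rows and columns of $w$ preserves this property, and lets us assume that the third row and the third column consist of ones. The four permutations with $\sigma(1)\ne1$ then give
\[
w_{12}w_{21}=w_{12}=w_{21}=w_{22}.
\]
So these entries equal $1$. If $u_{11}\ne0$, the remaining permutations give $w_{11}=1$.

Thus, up to scaling of the rows, $u'_{ja}=t_au_{ja}$ for some nonzero $t_1,t_2,t_3$. The rows of $u'$ lie on $Q$, so $(t_1^2,t_2^2,t_3^2)$ is in the kernel of $(u_{ja}^2)$. This kernel is spanned by $(1,1,1)$, and hence $u'\in Gu$.
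\end{proof}

In particular $-K_{\widetilde V}=\varphi^*\OO_V(1)$ is nef and big.

\begin{lem}\label{lem:rigid}
$H^1(\widetilde V,T_{\widetilde V})=0$.
\end{lem}
\begin{proof}
Let $E\subset W$ be the exceptional divisor and $\Pi\subset\widetilde V$ its image. The sheaf $T_{\widetilde V}(-\log\Pi)$ is the $G$-invariant part of the direct image of $T_W(-\log E)$. The direct image of $T_W(-\log E)$ on $Q^3$ is $T_{Q^3}\otimes I_S$, and the higher direct images vanish. Hence
\[
H^1\big(\widetilde V,T_{\widetilde V}(-\log\Pi)\big)=H^1(Q^3,T_{Q^3}\otimes I_S)^G.
\]
Since $H^1(Q^3,T_{Q^3})=0$, the right side is a quotient of $(\bigoplus_{s\in S}T_sQ^3)^G$. This space is zero, because the stabilizers act by $-1$. Finally, the quotient $T_{\widetilde V}/T_{\widetilde V}(-\log\Pi)$ is the normal bundle of $\Pi$, and $H^1(\PP^2,\OO(-2))=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threefold}(2) and (3)]
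Let $\XX\to C$ be a toric degeneration with $X_t\cong V$ for $t\ne0$, and let $H$ be a relatively ample Cartier divisor. The Picard group of a very general fiber, and hence of the geometric generic fiber, is generated by the canonical class. So $H\sim-kK_\XX$ on the generic fiber for some $k>0$. Then $H+kK_\XX$ is linearly equivalent to a divisor supported in fibers. The fibers are reduced and irreducible, so this divisor is pulled back from $C$. Thus $-K_\XX$ is $\QQ$-Cartier and relatively ample, and the degeneration is anticanonical.

By Lemmas~\ref{lem:three} and~\ref{lem:small}, $V$ has a fibering pencil with three non-reduced members. This contradicts Theorem~\ref{thm:obstruction}(2), and proves (2).

If $\widetilde V$ is a fiber of an anticanonical toric degeneration, then by Lemma~\ref{lem:rigid} all nearby fibers are isomorphic to $\widetilde V$. There are uncountably many of them, so Lemma~\ref{lem:three} gives the same contradiction.
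\end{proof}

\subsection*{The smooth hypersurfaces}

Choose integers $n_1,n_2,n_3\ge2$ with $n_1+n_2+n_3=n-3$. Consider the free abelian group with basis $\xi,\zeta,h_1,h_2,h_3$, and put $h=h_1+h_2+h_3$. For $i=1,2,3$ take variables of the following degrees.
\begin{center}
\begin{tabular}{|c||c|c|c|}
\hline
variable & $x_i$ & $y_i$ & $z_{i0},\dots,z_{in_i}$\\
\hline
degree & $\xi-2h_i$ & $\zeta+h_i-h$ & $h_i$\\
\hline
\end{tabular}
\end{center}
Let $\Omega$ be the open set where each of the five vectors $x,y,z_1,z_2,z_3$ is nonzero. The grading defines a free action of $(\CC^*)^5$ on $\Omega$. The quotient $Z$ is a smooth projective toric variety of dimension $n+1$. It is a $\PP^2\times\PP^2$-bundle over $\PP^{n_1}\times\PP^{n_2}\times\PP^{n_3}$.

The three monomials $t_i=x_iy_i^2$ have the same degree $F=\xi+2\zeta-2h$. Put
\[
Y=\{t_1+t_2+t_3=0\}\subset Z.
\]
The derivatives of the equation with respect to the $x_i$ have no common zeros on $\Omega$, so $Y$ is smooth. Its fibers over $\prod\PP^{n_i}$ are copies of a divisor of bidegree $(1,2)$ in $\PP^2\times\PP^2$, namely the member of the Mori--Mukai family 2.24 with a $2$-torus action (see \cite{Su}). In particular $Y$ is connected.

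\begin{lem}\label{lem:fano}
The variety $Y$ is Fano. If all $n_i\ge4$, then $Z$ is Fano as well.
\end{lem}
\begin{proof}
The classes $h_i$ are base point free. So are $\xi$ and $\zeta$, because of the sections $x_iz_{ia}^2$ and $y_iz_{ja}z_{kb}$ with $\{i,j,k\}=\{1,2,3\}$. A curve of degree zero for all $h_i$ lies in a fiber $\PP^2\times\PP^2$, where $\xi+\zeta$ is ample. So every combination of the five classes with positive coefficients is ample. Adding the degrees of the variables and using adjunction, we get
\[
-K_Z=3\xi+3\zeta+\sum(n_i-3)h_i,\qquad -K_Y=\Big(2\xi+\zeta+\sum(n_i-1)h_i\Big)\Big|_Y.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:pencilY}
The restriction of $F$ to $Y$ is a fibering pencil with three non-reduced members.
\end{lem}
\begin{proof}
Take a monomial of degree $mF$. Let $a_i$ and $b_i$ be its exponents in $x_i$ and $y_i$, and let $c_i$ be its degree in $z_i$. Then
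\[
\sum a_i=m,\qquad\sum b_i=2m,\qquad c_i=2a_i-b_i.
\]
The numbers $c_i$ are nonnegative and their sum is zero. So they all vanish, and the monomial is $\prod t_i^{a_i}$. Hence $h^0(Z,mF)=\binom{m+2}2$.

The complement of $\Omega$ in the affine space has codimension three. So $H^1(\Omega,\OO)=0$, and every line bundle on $Z$ has vanishing $H^1$. Therefore
\[
h^0(Y,mF)=\binom{m+2}2-\binom{m+1}2=m+1.
\]
The base locus $\{t_1=t_2=t_3=0\}$ meets each fiber $\PP^2\times\PP^2$ in a union of lines, so it has codimension two in $Y$. The three members $\{x_iy_i^2=0\}$ are distinct and non-reduced.
\end{proof}

The next lemma is a special case of the deformation invariance in \cite{dFH}. We derive it from Siu's extension theorem \cite{Si} (see also \cite[Theorem 1]{Pa}). That theorem says that in a smooth projective family over a disc, if $A$ is a line bundle with a smooth semipositive metric and $k\ge1$, then every section of $kK+A$ on a fiber extends to the family.

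\begin{lem}\label{lem:invariance}
Let $Y$ and $Y'$ be deformation equivalent Fano manifolds. For every divisor $D$ on $Y$ there is a divisor $D'$ on $Y'$ with $h^0(Y',mD')=h^0(Y,mD)$ for all $m\ge1$.
\end{lem}
\begin{proof}
It suffices to treat a smooth family of Fano manifolds $Y_s$ over a disc. Since $H^1(Y_s,\OO)=H^2(Y_s,\OO)=0$, the exponential sequence shows that $\OO(D)$ extends to a line bundle $L$ on the family. Fix $m$ and $s$. For large $k$ the bundle $A=mL-kK$ has a smooth semipositive metric near $Y_s$. So all sections of $mL=kK+A$ extend from $Y_s$ to a neighborhood. Together with semicontinuity, this shows that $h^0(Y_s,mL)$ is locally constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:manifolds}]
Part (1) follows from Lemma~\ref{lem:fano}. The equations $t_1=t_2=t_3$ define a subtorus of dimension $n-1$ in the torus of $Z$. It preserves $Y$ and acts freely on the intersection of $Y$ with the open orbit. This gives (2).

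By Lemmas~\ref{lem:pencilY}, \ref{lem:hilbert} and~\ref{lem:invariance}, every Fano manifold deformation equivalent to $Y$ has an effective divisor $D$ with
\[
h^0(mD)=1+\sum_{i=1}^3\lfloor m/\mu_i\rfloor,\qquad\mu_i\ge2.
\]
We saw in Section~\ref{sec:pencil} that this function does not count lattice points in the dilates of a rational polytope. If one fiber of an anticanonical toric degeneration is such a manifold, then so are all nearby fibers. This contradicts Theorem~\ref{thm:obstruction}(1).
\end{proof}

\section{Some consequences}\label{sec:applications}

A toric Landau--Ginzburg model in the sense of \cite{Pr} is a Laurent polynomial whose Newton polytope defines, among other requirements, a toric Fano degeneration of the given variety. We take this degeneration to be $\QQ$-Gorenstein, as in \cite{ACC,Co}. Then Theorem~\ref{thm:manifolds} gives the following.

\begin{cor}
There are smooth Fano hypersurfaces in smooth toric Fano varieties whose deformation families have no toric Landau--Ginzburg model.
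\end{cor}

In \cite{Ga} a conifold transition leads from a Fano threefold to a toric almost Fano threefold. For other conifold transitions even the existence of a toric limit can be lost.

\begin{cor}
There is a conifold transition from a family of smooth Fano threefolds that has an anticanonical toric degeneration to a rigid almost Fano threefold that has none.
\end{cor}
\begin{proof}
The threefold $V$ is smoothed to a general intersection of a quadric and a cubic. These intersections degenerate to the normal toric variety $\{x_1x_2=y_1^2,\ x_3y_2y_3=y_1^3\}$, cf.\ \cite{ILP}. Now apply Theorem~\ref{thm:threefold}(3).
\end{proof}

Let $Y$ be a klt Fano $n$-fold with a faithful action of a torus $T$ of dimension $n-1$. Since $Y$ is rationally connected, $\CC(Y)^T=\CC(f)$ for a rational function $f$. We call the pencil defined by $f$ the \emph{invariant pencil}.

\begin{cor}\label{cor:criterion}
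Suppose that the invariant pencil of $Y$ is fibering. Then the following are equivalent.
\begin{enumerate}
\item There is an anticanonical toric degeneration with $X_t\cong Y$ for $t\ne0$.
\item The invariant pencil has at most two non-reduced members.
\end{enumerate}
\end{cor}
\begin{proof}
Theorem~\ref{thm:obstruction} shows that (1) implies (2). The converse is the construction of Ilten and S\"u\ss\ \cite{IS}, which we recall.

Assume that the members over all $p\ne0,\infty$ are reduced. Choose semi-invariant rational functions $\chi^u$, multiplicative in the weight $u\in\ZZ^{n-1}$, and an invariant anticanonical divisor $\sum k_EE$. A section of $-mK_Y$ of weight $u$ has the form $\chi^ug(f)$ with $g\in\CC(\PP^1)$.

The invariant prime divisors dominating $\PP^1$ impose finitely many linear inequalities on $(m,u)$. The member $\sum\mu_EE$ over $p$ imposes the inequality
\[
\ord_pg\ge-\phi_p(m,u),\qquad \phi_p(m,u)=\min_E\frac{mk_E+\ord_E\chi^u}{\mu_E}.
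\]
The functions $\phi_p$ are concave and piecewise linear, and almost all of them are zero. For $p\ne0,\infty$ they take integer values at lattice points. So the possible values of $j=\ord_0g$ are exactly the integers with
\[
-\phi_0(m,u)\le j\le\sum_{p\ne0}\phi_p(m,u).
\]
Thus the triples $(m,u,j)$ form the set of all lattice points of a rational polyhedral cone. They are the values of a valuation of full rank on the anticanonical ring.

By \cite{An} we get a flat degeneration of $(Y,-K_Y)$ to a polarized normal toric variety. Its special fiber is reduced and irreducible, so the polarization is proportional to $-K$ on the whole family, as in the proof of Theorem~\ref{thm:threefold}(2).
\end{proof}

\section{Generalizations and limitations}\label{sec:generalizations}

We have used Theorem~\ref{thm:obstruction}(1) only when the polytope is a segment. It applies to divisors of any Iitaka dimension. So every property of the lattice point functions of rational polytopes gives a necessary condition for an anticanonical toric degeneration to exist.

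Normality of the limit is used throughout, and our results say nothing about the non-normal limits studied, for instance, in \cite{KMM}. For $V$ all polarizations are excluded, because its Picard number is one. For $\widetilde V$ and for the manifolds of Theorem~\ref{thm:manifolds} we exclude only anticanonical degenerations, which include all those used in mirror symmetry for Fano varieties.

We do not decide whether every family of smooth Fano fourfolds has a toric degeneration. Nor do we decide this for smooth Fano varieties of Picard number one. In dimension at least two these have no fibering pencils, so a different obstruction would be needed.

\end{document}
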